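# Edit Distance of Polyregular Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distance between two word-to-word functions is the supremum, over all inputs, of the edit distance between their outputs. Aiswarya, Manuel and Sunny proved it computable for one-way functional transducers, and raised the question for two-way and polyregular transducers. We prove that it is computable for all polyregular functions, under each of the Levenshtein, longest common subsequence, Damerau–Levenshtein, Hamming, transposition and conjugacy metrics. In particular, one can decide whether the distance is finite and whether it is at most a given $k$. The case $k=0$ is the equivalence problem for polyregular functions. The proof evaluates both functions on one generic nonstandard input and develops a normal form for products of nested loops in a free group.

## 1 Introduction

Two programs that transform words can differ and still be nearly the same, in that a bounded number of edits always turns one output into the other. Aiswarya, Manuel and Sunny [1] call such programs *close*. They decide closeness of one-way functional transducers and compute the least bound.

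Their method uses the fact that the pairs of outputs form a rational relation. This fails for two-way transducers. It fails more seriously for *polyregular functions*, which are computed by nested loops over the input and have outputs of polynomial length. Both cases are left open in [1].

**Example 1.1.** On input $a^nb^m$, let
$$f_1=\prod_{0\le t<nm}a^tb,\qquad f_2=\prod_{0\le t<nm}ba^t .$$
Both are polyregular: run through the pairs formed by an $a$ and a $b$, and at each pair print one $a$ for every earlier pair. Moving the last letter of $f_1$ to the front gives $f_2$, and the Levenshtein distance is $2$.

Now let $f_1$ have the $a$'s in its outer loop and $f_2$ the $b$'s. Their loop counters at corresponding outputs are related by $im+j=j'n+i'$, so no finite-state device synchronises the two programs. In contrast, $\prod_t a^tba^tc$ and $\prod_t a^tca^tb$ have identical loops and identical letter counts, but are not close.

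We show that **the distance between two polyregular functions is computable for all six metrics studied in [1]** (Theorem 3.6).

The proof has three parts.

1. We express the outputs by *loop terms* with values in a free group. One generic nonstandard input detects all identities between such terms.
2. We show that the value of a term is made of finitely many segments of *lines*, arranged in finitely many levels. Lines generalise periodic words, and two lines with a long overlap coincide. This gives a computable normal form.
3. We show that a finite alignment at the generic input is an identity between terms, and so is valid for every input. The normal form decides whether such an alignment exists.

The algorithm handles only finite terms. Nonstandard objects occur only in its correctness proof.

### 1.1 Related Work

The closest work is [1], which rests on the conjugacy test of [2]. Mathew and Sunny [18] extend computability to finite-valued one-way transducers. Dartois et al. [9] determine the complexity for Hamming distance, and Filiot et al. [12] study approximate determinisation and related problems. All these results concern one-way machines.

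Equivalence of deterministic two-way transducers is decidable [13]. For polyregular functions it is stated as open in [4, 6], and a higher-order version is undecidable [4]. We do not assume it. It follows from our normal form.

Several ingredients are borrowed.

- Factorisation forests [21] are a standard tool for polyregular functions [5], and our statistics are relatives of $\mathbb Z$-polyregular functions [8].
- Lemma 2.1 combines the cancellation norm of [7] with the traces of [15].
- Aligning words by repeatedly removing common prefixes is the method of [14].
- Turning a solution for generic values into a formal solution goes back to Merzlyakov [19].
- Our normal form is inspired by Lyndon's group with polynomial exponents [16] and its description by non-Archimedean words [20, 10]. Those works treat powers of a fixed element, whereas the body of one of our loops changes at every iteration.

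### 1.2 Organisation of the Paper

Section 2 recalls the model and the metrics. Section 3 introduces loop terms, reduces the problem to them, and states the main theorem. Section 4 constructs generic inputs, and Section 5 develops the normal form. Section 6 decides closeness and $k$-closeness. Section 7 concludes.

## 2 Preliminaries

### 2.1 Polyregular Functions

A function $A^*\to B^*$ is *polyregular* if it is computed by a for-program
$$P::=\ \textsf{if }\psi(x_1,\dots,x_l)\textsf{ output }b\ \mid\ P;P\ \mid\ \textsf{for }x{\uparrow}\ P\ \mid\ \textsf{for }x{\downarrow}\ P .$$
Loops run over the input positions, upwards or downwards, and $\psi$ is an MSO formula.

The for-programs of [3] use Boolean variables instead. By induction on the program, the values of those variables are MSO-definable from the current positions, so such programs can be put in the form above. Pebble transducers and MSO interpretations define the same class, effectively [3, 5]. The class contains the functions of deterministic two-way transducers.

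### 2.2 Edit Distances and the Free Group

Let $F$ be the free group on $B$, and call the elements of $B^*$ *positive*. We use the following facts [17].

- $F$ is torsion-free, and commuting elements are powers of a common element.
- Each $g\ne1$ translates the Cayley tree along an axis.
- The Magnus map $b\mapsto1+X_b$ embeds $F$ into noncommutative power series. We write $g_\omega$ for the coefficient of a nonempty word $\omega$.

An edit distance counts the least number of allowed operations, and is $\infty$ if they do not suffice. In the table, $b,c$ range over $B$.

| Metric | Operations | Relators $\mathcal R_d$ |
|---|---|---|
| Longest common subsequence | insertion, deletion | $b$ |
| Levenshtein | the above, substitution | $b,\ b^{-1}c$ |
| Damerau–Levenshtein | the above, adjacent swap | $b,\ b^{-1}c,\ [b,c]$ |
| Hamming | substitution | $b^{-1}c$ |
| Transposition | adjacent swap | $[b,c]$ |
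| Conjugacy $d_c$ | cyclic shift by one letter | not used |

The first three form the *Levenshtein family*.

**Lemma 2.1.** Let $u,v$ be positive. For $d\neq d_c$, $d(u,v)$ is the least number of conjugates of elements of $\mathcal R_d^{\pm1}$ with product $u^{-1}v$. Also, $d_c(u,v)=\min\{|z|:z\in F,\ uz=zv\}$.

*Proof.* Each edit contributes one conjugate of a relator.

Conversely, draw the dual of a van Kampen diagram with $k$ faces. It is a rectangle containing $k$ discs and disjoint oriented arcs labelled by letters. Arcs leave the letters of $u$ at the top and enter those of $v$ at the bottom. A disc for $b$ starts or ends an arc, a disc for $b^{-1}c$ relabels one, and a disc for $[b,c]$ lets two cross.

Following the arcs gives a partial matching of positions. Every unmatched position uses a disc of the first kind. Every matched pair with different letters uses one of the second kind, and every inversion uses one of the third. Deleting, sorting, substituting and inserting therefore turns $u$ into $v$ with at most $k$ allowed edits.

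Finally, positive words are cyclically reduced. So if $uz=zv$ and $u\ne1$, then $z$ lies on the axis of $u$, and $v$ is a shift of $u$ by $|z|$ letters. The converse is clear. ∎

## 3 Distance between Polyregular Functions

### 3.1 Comparing Functions

Following [1], put $d(f_1,f_2)=\sup_w d(f_1(w),f_2(w))$. The functions are *close* if this is finite, and *$k$-close* if it is at most $k$.

We consider total functions. For partial functions with regular domains, one first compares the domains and then outputs $\varepsilon$ outside them.

### 3.2 Loop Terms

A *signature* is a finite rooted tree of *sorts*. Each sort has an ordered finite list of *fields*. Each field targets a child sort, and each child is the target of some field. Starting from the leaves, we define elements and pointers.

- An *element* of sort $\sigma$ assigns to each field a pointer of the target sort.
- A *pointer* of sort $\sigma$ is a pair $x=(\xi,n)$. Here $|x|=n\in\mathbb Z$ is its *index*, and $\xi$ is a $\mathbb Z$-indexed sequence of elements, equal to $o$ at all sufficiently negative positions.

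The trivial element $o$ holds the pointer $(o^{\mathbb Z},0)$ in every field. We write $x+c=(\xi,n+c)$, and $x.\alpha$ for field $\alpha$ of $\xi(n)$.

*Pointer terms* are built from variables by these two operations. *Integer terms* are integer affine combinations of integer variables and indices of pointer terms. For an integer $y$, the notation $|y|$ means $y$ itself.

**Definition 3.1.** *Loop terms*, or simply *terms*, are built from $1$ and letters by products, inverses and loops $\prod_{s\le y<t}T(y)$. The bounds are both integer terms, or both pointer terms of the sort of $y$. The *depth* of a term is its nesting depth of loops.

The value of a loop is $\Phi(s)^{-1}\Phi(t)\in F$, where $\Phi(y+1)=\Phi(y)T(y)$. For integers we set $\Phi(0)=1$.

For pointers, $T(\xi,n)$ has bounded look-ahead, by induction: it ignores the elements beyond $n+K$ for a constant $K$. We set $\Phi(o^{\mathbb Z},0)=1$ and $\Phi(\xi,n)=\Phi(o^{\mathbb Z},n)$ for $n\ll0$. For bounds in one sequence with $|s|\le|t|$, the loop is the usual product.

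The *step* of a term $\Phi(y)$ is $\Phi(y)^{-1}\Phi(y+1)$.

*Statistics* form the least $\mathbb Q$-algebra of functions that contains the integer terms and is closed under substitution of pointer terms and under sums $\sum_{s\le y<t}$. Sums are defined like loops. A statistic *depends on the data* of $y$ if its dependence on $y$ is not through $|y|$ alone.

**Lemma 3.2.**

1. Every statistic is a polynomial in the integer variables and the indices of the pointer variables. Its coefficients are sums of products of *index-free* statistics of single pointers, meaning ones invariant under translating $(\xi,n)$. Linear dependencies between statistics are computable.
2. For every finite-dimensional space $W$ of statistics of one pointer there is a $K'$ with the following property. If $Q\in W$ is not identically zero at index $n$, then any $\xi$ can be changed inside $[n-K',n+K']$ so that $Q(\xi,n)\ne0$.
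3. Every Magnus coefficient of a term is a computable statistic.

*Proof.* Consider the index-free functions
$$\sum_{j_1<\dots<j_r\le n+K}w_1(j_2-j_1)\cdots w_r(n+K-j_r)\ s_1(\xi(j_1))\cdots s_r(\xi(j_r)).$$
Here the $w_i$ are eventually polynomial, and the $s_i$ are statistics of the fields with $s_i(o)=0$. Together with the index, these functions generate all statistics of one pointer, for the following reasons.

- A statistic of the current element is a constant plus a function with $r=1$.
- A shift changes $K$.
- A product is a sum over the interleavings of two tuples. Moreover, $w(i+i')$ is a finite sum of products of eventually polynomial functions of $i$ and of $i'$. So the span of these functions is an algebra.
- Summation replaces $w_r$ by partial sums, after writing the summation index as $n$ minus a difference. For $r=0$ it sums a polynomial.

Other variables factor out of these operations.

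Now expand the $s_i$ in a basis, which is computable by induction on the sort. The elements at different positions vary independently. So the resulting weights, as functions of $(j_1-n,\dots,j_r-n)$, are uniquely determined. This proves (1).

For (2), take $r$ maximal with a nonzero weight at index $n$. The weights lie in a fixed finite-dimensional space, so this one is nonzero at a tuple within a fixed distance $K'$ of $n$. By maximality, the elements outside the window do not affect the coefficient of the corresponding product. Hence $Q$ is a nonzero function of the window.

For (3), induct on the term and on $|\omega|$. Products and inverses are immediate. For a loop, $\Phi_\omega(y+1)-\Phi_\omega(y)$ is a polynomial in coefficients of $T(y)$ and shorter coefficients of $\Phi(y)$. ∎

In particular, an identity between terms that holds on a coset of a finite-index sublattice of the integer variables holds everywhere. We call this *polynomiality*.

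For $x=(\xi,n)$, let $x^{[p]}$ be the pointer of index $p$ in the *frozen* sequence $j\mapsto\xi(\min(j,n))$.

**Lemma 3.3.** From a term $T(y)$ one can compute, without increasing depth, a term for $T(x^{[|x|+c]})$ for each constant $c$. One can likewise compute a term $T^\circ(x,p)$ that equals $T(x^{[p]})$ whenever $p-|x|$ exceeds a constant.

*Proof.* Induct on $T$, allowing several variables to be replaced at once in either way. A field of a frozen pointer is a field of some $x-c$.

Cut a loop with a frozen bound at $x-K$, where $K$ exceeds the look-ahead of its body. The part before the cut is an ordinary loop. It is followed by boundedly many iterations of the first kind, and possibly by an integer loop whose iterations are of the second kind. ∎

### 3.3 Reduction to Loop Terms

A *layout* gives each sort $\sigma$ one sequence $\xi_\sigma$, trivial outside an interval $[0,n_\sigma]$. Inside this interval, the fields with target $\tau$ point into $\xi_\tau$, at indices in $[0,n_\tau]$. These indices are nondecreasing when listed by position and then by field. A root pointer is *valid* if it lies in the interval of some layout.

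**Proposition 3.4.** From polyregular $f_1,f_2$ one can compute finitely many signatures, each with terms $U(x),V(x)$ in one root variable. The pairs $(U(x),V(x))$ with $x$ valid are exactly the pairs $(f_1(w),f_2(w))$.

*Proof.* Let $\ell$ bound the nesting depth of the programs. Put $r_l=2^{\ell+1-l}$ and $R=2^{\ell+3}$. Choose a morphism to a finite monoid such that each test is determined by the order of its positions, their letters, and the images of the factors they delimit.

*Patterns.* Patterns are built from $\varepsilon$ and letters by concatenation and by *stars*
$$\nu\,(c_1\nu+\dots+c_m\nu)^*,\qquad \nu=\nu_1\cdots\nu_{2R}.$$
All $\nu_j$ have one idempotent image $e$. Each *core* $c_i$ is $\varepsilon$ or has image $e$. Thus all words matching a pattern have the same image.

Finitely many patterns cover $A^*$. By Simon's theorem [21], every word has a factorisation tree of bounded height, in which each inner node is binary or has children of one idempotent image. So it suffices to cover $\Sigma^+$ by patterns of image $e$, for a finite set $\Sigma$ of such patterns.

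Induct on the set of factors of length $2R$ that a sequence over $\Sigma$ may contain. If there are none, there are finitely many sequences. Otherwise choose one such factor $\nu$ and cut at its leftmost disjoint occurrences. The remaining pieces avoid $\nu$, and they supply the cores and the two ends.

*Signature.* Fix a pattern. Each occurrence of a star gets a *round* sort, whose child is an *edge* sort.

- The enclosing sort (the root, or an edge sort) gets fields $\mathit{start},\mathit{end}$ into the round sort.
- The round sort has fields $\alpha_1,\dots,\alpha_m$ into the edge sort. Write $r.\alpha_{m+1}$ for $(r+1).\alpha_1$.
- An element of the edge sort describes one copy of $\nu$ and one core of each kind.

An instance of the star consists of the copies of $\nu$ from $\mathit{start}.\alpha_1$ to $\mathit{end}.\alpha_1$. The copies at $z$ and $z+1$ are separated by the core $c_i$ described at $z$, where $r.\alpha_i\le z<r.\alpha_{i+1}$ and $\mathit{start}\le r<\mathit{end}$. Valid pointers describe exactly the words of the pattern.

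*Configurations.* The *blocks* of a star instance are its $\nu_j$'s and its cores other than $\varepsilon$. A *configuration* $\kappa$ of $l$ positions records their paths in the pattern.

For each star instance containing some of the positions, it also records an ordered list of *clusters*. These are intervals of blocks, of specified lengths and more than $r_l$ apart. They contain the first block, the last block and the blocks of the positions, at specified places. The factor between consecutive clusters has image $e$, so $\kappa$ determines all tests.

For each subprogram $P$ we define a function $E_{P,\kappa}$ that equals its output in configuration $\kappa$. The same formulas define it when the conditions on the order and distance of clusters are dropped. We only require inner clusters to stay more than $r_l$ from the two extreme blocks.

Tests and sequencing are immediate. A downward loop is the inverse of an upward loop with inverted body. For an upward loop over $x$, descend through the pattern.

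At a star instance, enlarge each cluster by $r_{l+1}$ blocks on each side, within the instance. This gives disjoint *zones*. Treat their boundedly many blocks recursively, with $x$ joining the cluster.

In a gap between zones, $x$ starts a new cluster. Let $E(b)$ be the resulting product over the positions of a block $b$. It is defined for all blocks more than $r_{l+1}$ from the extremes, even outside this gap. Let $\Pi(b)$ be the signed product of $E$ from the middle of the first $\nu$ up to $b$. A gap from $b_1$ up to $b_2$ contributes $\Pi(b_1)^{-1}\Pi(b_2)$.

*Terms.* An *edge* consists of the right half of a $\nu$, the next core, and the left half of the next $\nu$. It is specified by $r,i,z$. By induction, $E_{P,\kappa}$ is a term once each cluster has an *anchor* at a known offset. An anchor is an edge, the first $\nu$, or the last $\nu$.

Clusters stray from their anchors by less than $\sum_lr_l<R$. So the patterns of the blocks in their zones are known, and the fields of those blocks are found at $z$ or $z+1$.

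Finally, $\Pi(b)$ consists of three parts: a loop over complete rounds, loops over the edges of the current round up to the anchor, and a bounded signed product from the anchor to $b$. In the first two parts, the new cluster is anchored at the edge being read. In the last part, it keeps the old anchor. ∎

### 3.4 Decidability Results

**Theorem 3.5.** It is decidable whether two loop terms are equal for all values of their variables.

**Theorem 3.6.** For each of the six metrics, closeness and $k$-closeness of polyregular functions are decidable. The distance is therefore computable.

Theorem 3.5 is proved in Section 5 and Theorem 3.6 in Section 6. By Proposition 3.4, we may fix one signature and one pair $U,V$.

## 4 Generic Inputs

We work in a countable nonprincipal ultrapower, with integers $\mathbb Z^*$ and free group $F^*$. Terms, statistics and the words $\omega$ are always standard. Two integers are *near* if their difference is finite, and *far* otherwise. "Almost all" means all but countably many.

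Besides transfer, overspill and underspill, we use two consequences of saturation. A countable internal set is finite. An infinite interval has an infinite subinterval avoiding any given countable set.

We fix below an internal layout with an infinite root interval. Its field pointers are pairwise far, and far from the ends of their intervals.

- A root position is *admissible* if it lies in the root interval, far from both ends.
- A position of another sort is *admissible* if it lies between field pointers of admissible positions.
- An admissible position is *free* if it is far from all field pointers.

Admissible positions form an interval in each sort and are closed under pointer terms. Each is obtained from a free one by a pointer term. Order the sorts with parents before children.

**Lemma 4.1.** The layout can be chosen as follows. Suppose a statistic $Q$ vanishes at free pointers, those of equal sort being pairwise far. Let $\sigma$ be the last of their sorts. Then $Q$ still vanishes if the pointers of sort $\sigma$ are replaced by arbitrary pointers with the same indices.

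*Proof.* It suffices to build, for each $N$, a finite layout with root length and gaps at least $N$ that works for the first $N$ statistics. Here "far" is replaced by a distance depending only on $Q$.

Fill the sequences in the order of the sorts. Regard field pointers into unfilled sequences as independent variables with prescribed indices. We maintain a finite set of statistics in these variables and keep each of them nonzero. Sort $\sigma$ is handled in three steps.

First, consider each $Q$ and each suitably separated tuple of positions whose last sort is $\sigma$. Substitute the sequences already filled, and treat the positions of sort $\sigma$ as further variables with prescribed indices. Add the result to the set if it is nonzero.

Second, substitute a sequence of independent element variables for $\xi_\sigma$. Each member of the set stays nonzero. Indeed, its variables of sort $\sigma$ have disjoint windows, and Lemma 3.2(2) applies to them from left to right. The window size depends only on $Q$. This is because everything arising from $Q$ is a polynomial of bounded degree in finitely many fixed one-pointer statistics, evaluated at various pointers.

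Third, the members of the set are now nonzero polynomials in the indices of the new field pointers. Choose these indices increasing, with large gaps, so that no member vanishes.

At the end, every member is a nonzero number. So if $Q$ vanishes at a tuple, the statistic considered for that tuple was zero. This is the claim. ∎

*Parameters* are tuples $\lambda$ of elements of $\mathbb Z^*$ and admissible pointers. We use the following terminology.

- Parameters $\lambda'$ *specialise* $\lambda$ if every statistic vanishing at $\lambda$ vanishes at $\lambda'$. Mutual specialisations are *equivalent*.
- A parameter $y$ is *generic over $\lambda$* if every statistic vanishing at $(\lambda,y)$ vanishes at $(\lambda,y')$ for all values $y'$.
- A tuple is *generic* if only the zero statistic vanishes at it.
- An identity *holds at $\lambda$* if it holds for all values of its remaining variables.

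If $y$ is generic over $\lambda$ and $\lambda'$ specialises $\lambda$, then every $(\lambda',y')$ specialises $(\lambda,y)$. This follows by separating variables with Lemma 3.2(1).

**Lemma 4.2.**

1. Almost all $y$ are generic over $\lambda$.
2. An identity $D=1$ holds at $\lambda$ if and only if all $D_\omega$ vanish identically at $\lambda$. Hence identities pass to specialisations, and an identity true at a generic $y$ is true for all $y$.
3. Let $u$ range over an uncountable set of integers. Let $y_u$ be free pointers, and let $y'_u$ be integers or free pointers. Assume both indices are nonconstant affine functions of $u$ with standard slopes. Suppose statistics $P,P'$ satisfy $P(\lambda,y_u)=P'(\lambda,y'_u)$, and $P(\lambda,y)$ depends on the data of $y$. Then $y'_u$ has the sort of $y_u$, and $|y'_u|-|y_u|$ is a finite constant.

*Proof.* (1) For integers, this is a statement about roots of polynomials. For pointers, suppose $\sum_{i\le n}c_iQ_i(y)$ has uncountably many admissible zeros, where the $Q_i$ are linearly independent and $0\neq c\in(\mathbb Q^*)^n$. After substituting a pointer term for $y$, we may assume that the zeros are free.

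The determinant $\det(Q_i(y_k))$ is a nonzero statistic. Choose $n$ pairwise far zeros at whose indices it is not identically zero. By Lemma 4.1 it is nonzero at these zeros, which contradicts $c\ne0$.

(2) One direction is clear. For the other, we may assume that the pointers of $\lambda$ are free, and pairwise far within each sort. Let $S$ be the ring of their index-free statistics. Applying Lemma 4.1 sort by sort shows that evaluation at $\lambda$ is injective on $S$.

The ring of all statistics is $S[\bar n]$, where $\bar n$ lists the integers and indices. The kernel of evaluation is a prime ideal $\mathfrak p$ with $\mathfrak p\cap S=0$. Take a Gröbner basis of $\mathfrak p$ over the fraction field of $S$ and clear denominators. This gives a finite $E\subseteq\mathfrak p$ and a nonzero $q\in S$ such that every element of $\mathfrak p$, multiplied by some power of $q$, lies in the ideal $(E)$.

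Thus all $D_\omega$ vanish identically at every standard tuple where $E$ vanishes and $q$ does not. By the Magnus embedding, $D=1$ holds at those tuples. Transfer this statement to $\lambda$.

(3) Suppose $P'$ depends only on the index. Then the equation is a linear relation between statistics of $y_u$. By the proof of (1) it holds identically, contrary to the assumption on $P$. So both sides depend on data. By symmetry, let $y'_u$ have the later sort.

Suppose the conclusion fails. Then for almost all $u$, the two pointers are far or of different sorts. Write the equation as a linear relation on vectors $v_u=(Q_i(y_u),Q'_i(y'_u))_i$. Choose a maximal family $u_1,\dots,u_r$ with pairwise far pointers and independent vectors.

For almost all $u$, every $(r+1)$-minor of $v_{u_1},\dots,v_{u_r},v_u$ vanishes. By Lemma 4.1, these minors still vanish when $y'_u$ is replaced by any pointer of the same index. The modified vector therefore satisfies the linear relation too. So $P'$ is independent of the data at infinitely many indices, and hence at all of them. This is a contradiction. ∎

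## 5 Lines and Normal Forms

Let $\mathbb G\le F^*$ consist of the values of all terms at all parameters. It is convex in the Cayley tree. Indeed, a vertex on the geodesic of a product or a loop lies on the geodesic of one factor or one iteration. Note that a convex subgroup contains all factors of its reduced words.

### 5.1 Tracks

Fix a set $\mathcal U$ of primitive cyclically reduced words of $F$, one for each class under conjugation and inversion.

A *1-frame* is a term $pu^y$, with $u\in\mathcal U$, an integer variable $y$, and a term $p$ not containing $y$. Its only *flag* is itself. Its *marks* are $p_t=pu^t$, and we put $m=1$.

For $j\ge2$, a *$j$-frame* $\Phi$ consists of a variable $y$ and $m\ge1$ pairs $(\Phi_i^-,\Phi_i^+)$, $0\le i<m$, of $(j-1)$-frames whose terms may contain $y$. We let $y$ range over $\mathbb Z^*$ or over the admissible pointers. We write $\Phi_t^\pm$ for $\Phi_i^\pm$ at $y$, where $t=m|y|+i$.

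- The *flags* of $\Phi$ are those of the $\Phi_i^\pm$, with $y$ as a new first coordinate.
- Every frame has an *origin*. It is $0$ if $y$ is an integer, and a specified pointer term otherwise.
- The *base point* of a frame is its mark at $t=m|\text{origin}|$.
- The base point of $\Phi_t^\pm$ is written $p_t^\pm$. The *marks* of $\Phi$ are $p_t=p_t^-$.

For example, $\prod_y a^yb$ gives a 2-frame with $m=1$. Its flags describe the powers of $a$ starting at the two ends of each block $a^y$.

The *net* of a 1-frame is its sequence of marks, up to translation of the index. The net of a $j$-frame is the sequence of sets $\{\operatorname{net}\Phi_t^-,\operatorname{net}\Phi_t^+\}$, for $t\in\mathbb Z^*$. If $y$ is an integer, this sequence is taken up to $t\mapsto\pm t+c$. If $y$ is a pointer, it ranges over all positions of the layout's sequence and is taken as it stands, together with $m$ and the sort. Nets are internal objects.

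We define tracks, lines, runs and groups $G_j$ by induction. Put $G_0=F$, and write $p\approx_jq$ for $p^{-1}q\in G_j$.

**Definition 5.1.** Every 1-frame is a *1-track*. For $j\ge2$, a $j$-frame is a *$j$-track at $\lambda$* if the following hold.

- **(T1)** For almost all $t$, $(\Phi_t^-,\Phi_t^+)$ is a run of level $j-1$ at $(\lambda,y)$. Its line $L_t$ differs from $L_{t+1}$, and $p_t^-\not\approx_{j-2}p_t^+\approx_{j-2}p_{t+1}^-$.
- **(T2)** For every $t$, the values of the flags of $\Phi_t^\pm$ and $\Phi_{t+1}^\pm$ at all parameters lie in one coset of $G_{j-1}$.
- **(T3)** If $y$ is a pointer, some flag depends on its data. Moreover, let $c_i$ be the largest $c$ such that a flag of $\Phi_i^\pm$ depends on the element at $y+c$, or $-\infty$ if there is none. Then $0$ is the least $t=mn+i$ with $n+c_i\ge0$.

The *line* of a $j$-track is $\bigcup_tp_tG_{j-1}$. The group $G_j$ is generated by $G_{j-1}$ and all quotients $p_t^{-1}p_{t'}$ of marks of a $j$-track. A *run* of level $j$ at $\lambda$ is a pair of $j$-tracks whose nets are equal at every specialisation of $\lambda$.

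A flag depends on something if one of its Magnus coefficients does so at $\lambda$. The last part of (T3) is a normalisation, which can be achieved by renumbering.

By (T2) and induction, all lines and all $G_j$ are convex. Also by (T2), tracks with the same net have the same line. At level $j$, a *coset* means a left coset of $G_{j-1}$, and $\approx$ means $\approx_{j-1}$. A segment is *long* if its ends lie in different cosets.

Next we define when $\Phi,\Phi'$ are *matched along* $\theta(t)=\epsilon t+c$, where $\epsilon=\pm1$ and $c\in\mathbb Z^*$. They are *matched at their origins* if, in addition, $\theta$ takes the index of one base point near that of the other.

- For $j=1$, we require $\epsilon=1$ and $p_t=p'_{\theta(t)}$.
- For integer variables, $\Phi_t^\pm$ and $\Phi'^{\,\pm\epsilon}_{\theta(t)}$ must be matched at their origins for every $t$. The signs and finite offsets involved must depend only on $t\bmod mm'$.
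- For pointer variables, we require equal sorts, $m=m'$ and $\theta(t)=t$. The inner frames must be matched at their origins for all values of the pointer, with signs and offsets depending only on $t\bmod m$.

A matching at the origins thus amounts to finitely many identities
$$\varphi(A\vec x)=\varphi'(A'\vec x)$$
between flags. The maps $A,A'$ fix pointer coordinates, and act on each integer coordinate by a standard affine map. Such a matching passes to specialisations and makes the nets equal.

### 5.2 Overlaps of Lines

The following is an analogue of the Fine–Wilf theorem.

**Proposition 5.2.** Let $\Phi,\Phi'$ be $j$-tracks.

1. The line of $\Phi$ contains a long segment, and each long segment in it meets infinitely many cosets.
2. If $p_s\approx p_t$ with $s,t$ far, then $\Phi$ is matched with itself along a reflection taking $s$ near $t$. Any two such reflections differ by a finite constant.
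3. If the two lines share two cosets and $p_s\approx p'_{s'}$, then the tracks are matched along some $\theta$ taking $s$ near $s'$. In particular, the lines are equal.

*Proof.* For $j=1$ this is the Fine–Wilf theorem, together with the choice of $\mathcal U$. Let $j\ge2$, and write $\sim$ for $\approx_{j-2}$.

Call $t$ *good* if (T1) holds at $t-1,t,t+1$. Remove from $[p_t,p_{t+1}]$ its overlaps with the preceding and following such segments, and call the remainder $\gamma_t$.

For good $t$, the overlaps lie in $L_{t-1}\cap L_t$ and $L_t\cap L_{t+1}$. By induction, each intersection is one $\sim$-class. So $\gamma_t$ is a segment in $L_t$ joining the distinct $\sim$-classes of $p_t$ and $p_{t+1}$.

The condition that a nondegenerate segment remains is internal. It therefore fails only finitely often in any internal range. A *stretch* is an internal interval on which it never fails. Along a stretch, the $\gamma_t$ concatenate to a geodesic, which we call its *core*. Any two marks are joined by a path made of finitely many cores of disjoint stretches and finitely many geodesics inside cosets.

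*Step 1: far indices of a stretch have marks in different cosets.* Otherwise the core between them is covered by finitely many lines of level $j-1$ and $\sim$-classes. One of these contains $\gamma_t\gamma_{t+1}$ for two consecutive good indices. It is not a $\sim$-class, and by induction it equals both $L_t$ and $L_{t+1}$. This is a contradiction, and (1) follows.

*Step 2: if two cores share a long segment, then their tracks are matched along some $\theta$ taking an infinite part of the first stretch into the second.*

By Step 1, we may shrink the common segment until all indices involved, on both sides, are good and their pointers are free. A segment $\gamma_t$ cannot overlap two consecutive $\gamma'$ in more than one $\sim$-class each, since their lines would both equal $L_t$. The same holds with the tracks exchanged.

So each $t$ has a unique partner $t'$ with $L_t=L'_{t'}$, and consecutive indices have consecutive partners, with a fixed orientation $\epsilon$. The classes $L_t\cap L_{t+1}$ also correspond. By induction, $\Phi_t^\pm$ and $\Phi'^{\,\pm\epsilon}_{t'}$ are matched at their origins.

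The index of the $\gamma'$ containing the start of $\gamma_t$ is an internal function of $t$, and it differs from $t'$ by at most one. Overspill therefore gives
$$(t_0+n)'=t_0'+\epsilon n+O(1)$$
throughout an infinite range of $n$. Write $n=mm'u+i$ with $0\le i<mm'$.

If both variables are integers, choose $u$ generic over all parameters in use. The inner matchings at this $u$ are identities. By Lemma 4.2(2) they hold for every $u$, as required.

Otherwise, suppose $\Phi$ has a pointer variable. Choose $i$ and a flag of $\Phi_t^\pm$ that depends on its data. There are only countably many possible finite offsets and inner matchings, so the same ones occur for uncountably many $u$.

Take one of the resulting identities for the chosen flag. By polynomiality, we can fix its other coordinates and a Magnus coefficient so that the dependence on data persists. Lemma 4.2(3) then shows that the two variables have the same sort and are near. Hence $m=m'$ and $\epsilon=1$.

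The inner matchings at a generic pointer now extend to all pointers, with $t'=t+c$ for a finite $c$. Matched flags depend on the same elements, so (T3) gives $c=0$.

*Step 3: proof of (2).* A track is never matched with itself along an infinite translation. For pointers this is part of the definition. For integers it would contradict Step 1 on the last, unbounded stretch. Consequently, any two reflections differ by a finite constant.

Suppose $p_s\approx p_t$ with $s<t$ far. The path between these marks contains a long core, whereas $[p_s,p_t]$ lies in one coset. Since we are in a tree, the path retraces a long part of this core along another core.

Step 2 gives a self-matching. It must be a reflection $\theta$, with centre between $s$ and $t$ and far from both. If $\theta(s)$ were far from $t$, we could repeat the argument for $p_{\theta(s)}\approx p_t$. This would give a second reflection with a far centre, which is impossible.

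*Step 4: proof of (3).* The lines share a long segment, so two cores do. Step 2 gives a matching $\theta_0$, and $p'_{\theta_0(s)}\approx p'_{s'}$. If $\theta_0(s)$ is near $s'$, we are done.

Otherwise, compose $\theta_0$ with the reflection from (2). This gives $\theta_1$ taking $s$ near $s'$, with $p_t\approx p'_{\theta_1(t)}$ for all $t$. Apply Step 2 to an infinite stretch whose image under $\theta_1$ is a stretch. By Step 1, the resulting matching differs from $\theta_1$ by a finite constant. ∎

**Corollary 5.3.** Suppose $q_{i-1}\not\approx q_i$ lie on a line $L_i$ of level $j$, for $1\le i\le m$, and consecutive lines are distinct. Then $[q_0,q_m]$ visits the cosets of the $q_i$ in order, and follows $L_i$ between them. The geodesic determines this sequence of lines.

*Proof.* Consecutive segments overlap only inside the coset of their common end. So the overlaps at the two ends of a segment are disjoint, and the remainders form a geodesic. Uniqueness follows from Proposition 5.2(3). ∎

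Fix a flag $\varphi$ of a track with line $L$. Let $\Lambda$ be the group of standard integer vectors $\vec v$, zero on pointer coordinates, such that
$$\varphi(\vec x+\vec v)=\rho_{\vec v}\,\varphi(\vec x)$$
for some $\rho_{\vec v}$ independent of $\vec x$. The elements $\rho_{\vec v}$ commute and fix every coset of $L$.

**Lemma 5.4.** If $\vec v\neq0$, then $\rho_{\vec v}\ne1$. Suppose $1\ne g\in\mathbb G$ and $gL=L$. Then $g$ commutes with some $\rho_{\vec v}\ne1$. If $g$ fixes one coset of $L$, it fixes all of them.

*Proof.* No nonzero translation $\vec w$, even a nonstandard one, leaves $\varphi$ invariant. To see this, fix generically the coordinates before the first nonzero coordinate of $\vec w$. Invariance under all multiples of $\vec w$ would put three pairwise far marks of the resulting track in one coset. This contradicts Proposition 5.2(2), and the first claim follows.

For each standard $n$, Proposition 5.2(3) gives an identity
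$$g^n\varphi(A_n\vec x)=\varphi_n(A'_n\vec x+\vec b_n).$$
There are finitely many possibilities for the flag $\varphi_n$, the linear maps $A_n,A'_n$, and the residue of $\vec b_n$ modulo $A'_n$. Only the first coordinate of $\vec b_n$ can be infinite.

Compare two exponents with the same data and use polynomiality. We obtain a power $h\ne1$ of $g$ with $h\varphi(\vec x)=\varphi(\vec x+\vec w)$, where only $w_1$ can be infinite. If it is finite, take $\vec v=\vec w$.

Otherwise, apply the same argument to $h^N\in\mathbb G$ for an infinite $N$. Some nonzero standard multiple of $N\vec w$ must then have all coordinates after the first finite. So those coordinates of $\vec w$ are zero.

The steps of $\varphi$ are now periodic in the first coordinate. Their Magnus coefficients are polynomials, so the steps are constant in that coordinate. Hence $\vec v=(1,0,\dots,0)$ lies in $\Lambda$, and $h$ is a power of $\rho_{\vec v}$.

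In either case, $g$ and $\rho_{\vec v}$ commute and have the same axis. The axis meets every coset of $L$, since it meets each segment $[q,\rho_{\vec v}q]$. For $q$ on the axis, the words $q^{-1}gq$ are cyclic shifts of one another. By convexity, either all or none of them lie in $G_{j-1}$. ∎

### 5.3 Reduced Forms

A run has *depth at most $\delta$* if three conditions hold.

- The quotient of any two of its flags is given by a term of depth at most $\delta$.
- This depth is less than $\delta$ when the flags belong to one track and their first coordinates differ by a constant.
- Its inner runs have depth less than $\delta$.

The depth of a single track is defined in the same way. Suppose two tracks of depth at most $\delta$ are matched at their origins, with base points $p,p'$. Evaluating one flag identity at the origins shows that
$$p^{-1}p'\text{ is given by a term of depth less than }\delta.\tag{5.1}$$

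The *piece* of a run is the quotient of its two base points. In a product of letters and pieces, we translate each run to its place along the product.

Such a product is a *reduced form of level $j\ge1$* if its highest level is $j$, all its pieces of level $j$ are long, and consecutive ones have distinct lines. Consecutive runs of level $j$ meet in a coset, called a *junction*. A product of letters is a reduced form of level $0$.

By Corollary 5.3, the level of a reduced form is the *rank* of its value, meaning the least $j$ such that the value lies in $G_j$.

**Proposition 5.5.** Let $D$ be a term of depth at most $\delta$.

1. At every $\lambda$, it has a reduced form whose runs have depth at most $\delta$ and are given by terms in $\lambda$.
2. Its rank does not increase under specialisation.

The proof is by induction on $\delta$ and uses the following lemma.

**Lemma 5.6.** Assume Proposition 5.5(2) below depth $\delta$. Let $\Phi$ be a track of depth at most $\delta$ at $\lambda$, and let $\lambda'$ specialise $\lambda$. Then $\Phi$ is a track at $\lambda'$ in each of these cases:

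1. $\lambda'$ is equivalent to $\lambda$;
2. the net of $\Phi$ at $\lambda'$ is the net of some track.

*Proof.* Induct on the level. Condition (T2) follows from the assumption on ranks. So does the relation $p_t^+\approx_{j-2}p_{t+1}^-$.

(1) Generic extensions of $\lambda$ and $\lambda'$ are equivalent. So the inner runs and the remaining rank condition carry over. If consecutive lines were equal at $\lambda'$, their tracks would be matched at their origins, and this matching would pass back to $\lambda$. Condition (T3) concerns only the vanishing of statistics.

(2) Let $\Psi$ be the track with the same net. For almost all $t$, the inner frames of $\Phi$ have the nets of inner tracks of $\Psi$. By induction they are tracks, and they form runs. Their lines are those of $\Psi$, so consecutive lines differ.

The points $p_t^-$ and $p_t^+$ lie in $L_{t-1}\cap L_t$ and $L_t\cap L_{t+1}$. These are distinct cosets of $G_{j-2}$, as they are for $\Psi$. This proves (T1).

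For a pointer variable, apply Proposition 5.2(3) to the inner tracks at a generic pointer. It matches the flags of $\Phi$ with those of $\Psi$ at the same $t$, for all pointers. Thus $\Phi$ inherits (T3). ∎

*Proof of Proposition 5.5.* Depth $0$ is trivial.

*Cyclic reduction of a loop.* Consider a loop $\Phi(s)^{-1}\Phi(t)$ whose step $T(y)$ has depth less than $\delta$. Take $y$ generic over $\lambda$. By induction, $T(y)$ has a reduced form, say of level $j$, with $m$ runs of that level. By Lemma 5.6(1) and its proof, what follows does not depend on the choice of generic $y$.

Suppose $m\ge2$ and the last line of $T(y)$ equals the first line of $T(y+1)$. Replace $\Phi(y)$ by the first base point of the last run. The new step has fewer runs of level $j$. Repeat this as long as possible.

Each replacement multiplies $\Phi(y)$ by a term $C(y)$ of depth less than $\delta$. Its rank is at most that of the original step, first at generic $y$ and then at all $y$ by induction. So $C(s)$ and $C(t)$ are covered by the induction hypothesis. The same applies to the similar adjustments below. Three cases remain.

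*Case A: the step has level $0$.* It is a constant word, hence trivial or conjugate to a power of some $u\in\mathcal U$. Up to constants, the loop is a piece of level $1$.

*Case B: the last and first lines differ.* The runs of $T(y)$, placed at $\Phi(y)$, form a $(j+1)$-frame satisfying (T1). Condition (T2) holds at generic coordinates, and hence everywhere by induction.

If $y$ is an integer, this frame is a track. If $y$ is a pointer and some flag depends on its data, renumber to obtain (T3). Two copies of the track, with origins moved to $s$ and $t$, form a run. Up to adjustments, the loop is its piece.

Suppose instead that no flag depends on the data of $y$. Replace $\Phi(y)$ by a flag whose other coordinates are fixed terms in $\lambda$. Its step $S(y)$ has Magnus coefficients depending only on $|y|$. Lemmas 3.3 and 4.2(2) give $S(y)=S^\circ(s,|y|)$. So the loop becomes an integer loop of no greater depth, and we start again with that loop.

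*Case C: $m=1$ and the lines agree.* Write the run as $(\Psi_y^-,\Psi_y^+)$. By Proposition 5.2(3), $\Psi_y^+$ and $\Psi_{y+1}^-$ are matched at their origins. Therefore, at every specialisation of $\lambda$ and every parameter $y$,
$$\operatorname{net}\Psi_y^-=\operatorname{net}\Psi_y^+=\operatorname{net}\Psi_{y+1}^- .$$
By internal induction, this net is independent of $y$.

Lemma 5.6(2) shows that $\Psi_s^-$ and $\Psi_t^-$ are tracks at $\lambda$. They form a run of level $j$, and up to adjustments the loop is its piece.

In all cases, we have also proved:

$(\dagger)$ A loop whose step has depth less than $\delta$ and generic rank at most $j$ has rank at most $j+1$.

*Proof of (1).* We can now write $D$ as a product of letters and pieces. At its highest level $j$, apply two rules.

- If consecutive runs have the same line, their adjacent tracks are matched at their origins. The two outer tracks therefore form a run. Replace the two pieces, and everything between them, by its piece.
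- If a piece is not long, its two tracks are matched at their origins. By (5.1), it is a term of depth less than $\delta$, and its rank is less than $j$. By induction, replace it by pieces of lower level.

Each rule removes a run of level $j$. If none remains, continue at the next level.

*Proof of (2).* The factorisation in (1) passes to any specialisation $\lambda'$. It suffices to show that a piece of level $j$ lies in $G_j$ at $\lambda'$.

The two nets remain equal at $\lambda'$. So the second base point is the value of a flag of the first frame, at admissible coordinates. Two kinds of terms have depth less than $\delta$ and generic rank less than $j$: the quotient of this flag by the mark with the same first coordinate, and the step between successive marks $p_{m|y|}$. By induction, they have rank less than $j$ at $\lambda'$ too. Now apply $(\dagger)$ at $\lambda'$. ∎

### 5.4 Computing Reduced Forms

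From now on, $\lambda$ is generic. An identity holds at $\lambda$ exactly when it holds for all values. Adding a generic loop variable gives another generic tuple, so the construction above stays within this setting.

**Lemma 5.7.** Suppose identities of depth less than $\delta$ are decidable. Let $\Phi,\Phi'$ be tracks of the same level and of depth at most $\delta$, with base points $p,p'$. The elements $g$ such that $\Phi$ and $g\Phi'$ are matched at their origins form a finite union of computable families
$$\{\,g_0\rho_{\vec v}^{-1}:\vec v\in\Lambda\,\}.$$
Here $\Lambda$ belongs to a flag of $\Phi'$. Each *connector* $p^{-1}gp'$ is a computable term of depth less than $\delta$.

*Proof.* For pointer tracks, first check that the indices of the origins differ by a constant. Fix a flag $\varphi$ of $\Phi$, using the first inner frame at every level. A matching includes an identity
$$\varphi(A\vec x)=g\,\varphi'(A'\vec x+\vec s).\tag{5.2}$$
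At each integer coordinate, $A$ multiplies by $m'$ and $A'$ by $\pm m$. These are the numbers of inner pairs at that level along the two flags. The vector $\vec s$ is standard, and zero on pointer coordinates.

There are finitely many choices of $\varphi',A,A'$. Conversely, (5.2) implies a matching at the origins, by Proposition 5.2.

For given $\vec s$, such a $g$ exists exactly when the two flags in (5.2) have equal steps in every coordinate. This is decidable, because the steps have depth less than $\delta$. By polynomiality, the solutions $\vec s$ form a coset of $\Lambda$, or there are none. It remains to compute this set.

Each Magnus coefficient of the steps gives finitely many conditions
$$P(\vec x)=P'(\vec x+A'^{-1}\vec s),$$
where $P,P'$ are rational polynomials in the integer coordinates. This is the shift equivalence problem (compare [11]). Over $\overline{\mathbb Q}$, its solutions are empty or form a translate of the space of directions along which $P'$ is constant. This set is defined over $\mathbb Q$, so it is computable and has a rational point if nonempty.

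Intersect more and more of these rational cosets, computing their integer points at each stage. If there are none, stop. Otherwise test one integer point and its translates by a lattice basis. If all are solutions, we have found the entire solution set. The rational cosets eventually stabilise, so the procedure terminates.

Evaluating (5.2) at the origins gives $g$ and the connector. ∎

Each family contains at most one computable *candidate* for $g=1$. If $\Lambda=0$, it is $g_0$.

Otherwise take $\rho=\rho_{\vec v}\ne1$ and a shortest $\omega$ with $\rho_\omega\ne0$. The centraliser of $\rho$ consists of the powers of one element. So $h\mapsto h_\omega$ is an injective homomorphism on it. The equation
$$(g_0)_\omega=(\rho_{\vec v})_\omega\tag{5.3}$$
is linear in $\vec v$, and can be solved by Lemma 3.2(1). Its solution, if there is one, gives the candidate.

*Proof of Theorem 3.5.* We show that reduced forms are computable at generic parameters. This suffices, since $D=1$ exactly when its reduced form has level $0$ and is a trivial word.

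Induct on depth, and within one depth on the highest level in a product of pieces. The proof of Proposition 5.5 needs three tests.

*Do two consecutive runs have the same line?* This holds exactly when Lemma 5.7, applied to their adjacent tracks, yields $g=1$. Let $J=p^{-1}p'$ be the product between them. For each candidate, compare its connector with $J$. Both are computable products of pieces of lower level, so induction applies.

*Is a piece long?* It fails to be long exactly when Lemma 5.7, applied to its two tracks, yields $g=1$. Here every $g$ stabilises the line. By Lemma 5.4, if $\Lambda=0$ then $g_0=1$. If $\Lambda\ne0$, then $g_0$ centralises the $\rho_{\vec v}$, so the family contains $1$ exactly when (5.3) is solvable. When it does, the corresponding connector equals the piece.

*On which elements does a flag depend?* It is independent of the data of $y$ exactly when its step satisfies $S(y)=S^\circ(s,|y|)$. It ignores the elements after $y+c$ exactly when freezing there does not change it. By bounded look-ahead, this last condition can be tested on a bounded product of steps. By Lemma 3.3, both are identities of smaller depth. For a flag that depends on data, decreasing $c$ finds the last dependence. ∎

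## 6 Closeness for Edit Distances

Fix a generic admissible root pointer $\lambda$, which exists by Lemma 4.2(1). It is valid. Let $H\le\mathbb G$ be the group of values of terms in $\lambda$. Until Section 6.3, assume $d\ne d_c$.

### 6.1 Deciding $k$-Closeness

**Lemma 6.1.** The median of three elements of $H$ belongs to $H$. In particular, the longest common prefix of two positive words in $H$ belongs to $H$.

*Proof.* Let $a,b,c$ lie in one coset of $G_j$, and let $z$ be their median. We induct on $j$, the case $j=0$ being clear.

Let $O=zG_{j-1}$. If $a\notin O$, we find $a'\in H\cap O$ in the same component as $a$ of the tree with $z$ removed. Doing the same for $b$ and $c$ preserves the median and lowers $j$.

Consider a line through $O$. By Proposition 5.2(2), removing the indices whose marks lie in $O$ leaves two intervals, or three with the outer two exchanged by a reflection. The marks of each interval lie in one component. So, outside $O$, the line meets at most two components.

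The geodesics $[a,b]$ and $[a,c]$ enter $O$ along the same line $L$. They cannot both leave it along $L$, since $L$ would then meet three components. Hence, in the reduced form of $a^{-1}b$ or $a^{-1}c$, a run on $L$ ends in $O$. Its second track is given by terms in $\lambda$ and has its base point in $O$.

Some interval of indices of this track has its marks in the component of $a$. Using the reflection if necessary, we can choose this interval to contain all sufficiently small infinite offsets from the origin, in one direction. Membership in a component is internal. By underspill, a mark at a finite offset lies in the component too. Take this mark as $a'$. ∎

**Proposition 6.2.** For $U,V$ from Proposition 3.4 and $k\in\mathbb N$, the following are equivalent.

1. $d(U(x),V(x))\le k$ for all valid $x$.
2. $d(U(\lambda),V(\lambda))\le k$.
3. There is an identity $U^{-1}V=\prod_iW_i^{-1}r_iW_i$ with at most $k$ factors, where the $W_i$ are terms and $r_i\in\mathcal R_d^{\pm1}$.

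*Proof.* Transfer gives (1)⇒(2), and Lemma 2.1 gives (3)⇒(1).

For (2)⇒(3), induct on $k$, for arbitrary positive $U,V\in H$. Cancel their longest common prefix. By Lemma 6.1 we remain in $H$, and by Lemma 2.1 the distance is unchanged.

An optimal sequence of edits touches finitely many letters. Cutting at the untouched letters gives
$$U=u_0\alpha_1u_1\cdots\alpha_ru_r,\qquad V=u_0\beta_1u_1\cdots\beta_ru_r,\tag{6.1}$$
with standard words $\alpha_i\ne\beta_i$ and $\sum_id(\alpha_i,\beta_i)=d(U,V)$.

Here $u_0$ is empty. Unless both words are empty, write $U=\alpha_1U'$ and $V=\beta_1V'$. Then
$$U^{-1}V=(U'^{-1}\alpha_1^{-1}\beta_1U')\,(U'^{-1}V').$$
Apply Lemma 2.1 to the first factor and induction to the second. The resulting identity holds at the generic $\lambda$, and hence everywhere. ∎

This decides $k$-closeness. Search in parallel for a valid input violating (1) and for an identity as in (3), checking identities with Theorem 3.5.

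### 6.2 Closeness w.r.t. Levenshtein, Hamming and Transposition Distances

Let $\mathcal N$ be the normal closure of $\mathcal R_d$ in $H$. By Proposition 6.2, closeness means $U^{-1}V\in\mathcal N$.

Let $\chi$ be the exponent sum. Call $g$ *balanced* if $\chi(g)$ is finite, for the Levenshtein family, or zero, for the Hamming and transposition distances. On $H$, this says that a computable statistic is constant or zero, respectively.

**Procedure $\mathrm{Test}(D)$.** Cyclically reduce $D$, by applying the cyclic reduction of Section 5.3 to the constant step $D$. This conjugates $D$. Let the result have level $j$, with $m$ runs of that level.

1. If $j=0$, accept exactly when this standard word lies in the normal closure of $\mathcal R_d$ in $F$. Depending on $d$, that subgroup is $F$, the kernel of $\chi$, or $[F,F]$.
2. If $j\ge1$ and $m=1$, reject.
3. Otherwise consider each of the $m$ cyclic junctions, rotating the form so that the junction lies inside it. Apply Lemma 5.7 to the two adjacent tracks. From each family choose one balanced $g$, if there is one; this is a linear problem in $\vec v$. Let $J=p^{-1}p'$ and $C=p^{-1}gp'$. Accept if, for one of these finitely many choices, both $J^{-1}C$ and $gD$ are accepted.

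The procedure terminates. Indeed, $J^{-1}C$ has rank less than $j$. The element $gD$ is obtained by replacing $J$ with $C$, which puts two consecutive runs on one line. So the pair $(j,m)$ decreases lexicographically in both calls.

The procedure is also sound. The element $J^{-1}C$ is conjugate to $g$, and $D=g^{-1}(gD)$. So every accepted element lies in $\mathcal N$.

**Proposition 6.3.** Suppose $D\in H$ is conjugate in $\mathbb G$ to $U^{-1}V$, for positive $U,V\in\mathbb G$ at finite distance. Then $\mathrm{Test}(D)$ accepts.

*Proof.* Induct on $(j,m)$. For $j=0$, the conditions in step 1 follow by comparing letter counts.

Let $j\ge1$. Cancel common prefixes and suffixes, so that $U^{-1}V$ is cyclically reduced. Translate all tracks so that $D$ acts on the tree as $U^{-1}V$. Connectors are unaffected by this translation.

The axis of $D$ reads copies of $U^{-1}V$. By Corollary 5.3, it also follows the lines of the cyclic form, repeated periodically. There is one exceptional case, when $m=1$ and $D$ stabilises the line. In either case $U^{-1}V$ has rank exactly $j$. In the exceptional case this follows from Lemma 5.4, because $D$ moves a coset of its line.

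*Finding a junction.* Take an alignment (6.1), and let $u_i$ be its first common factor outside $G_{j-1}$. Let $X,Y\in G_{j-1}$ be the prefixes of $U,V$ before it. Put
$$g=(U^{-1}X)(U^{-1}Y)^{-1}.$$
This element fixes the coset $O$ of the vertex $U^{-1}$. It maps the copy of $u_i$ on the $V$ side of the axis onto the copy on the $U$ side.

Let $L$ and $L'$ be the lines along which the axis enters and leaves $O$. Then $gL'$ and $L$ share a long segment, so they are equal.

If $L=L'$, then $g$ stabilises this line and fixes $O$, but moves another coset. This contradicts Lemma 5.4. Thus $O$ is a junction. The same argument with suffixes gives a second junction, where $V$ ends and $U^{-1}$ begins. Hence $m\ge2$.

At $O$, Proposition 5.2(3) puts $g$ in one of the families of Lemma 5.7. It is balanced, since $\chi(g)=|X|-|Y|$. So the procedure chooses some balanced $g'=g\rho^{-1}$ from this family. Here $\rho$ is balanced and fixes every coset of $L'$.

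*The recursive calls.* Extend $X$ and $Y$ by a common prefix of $u_i$. This does not change $g$. Choose the prefix so that $q=U^{-1}Y$ lies in an intermediate coset of a long segment $\gamma\subseteq L'$ of the copy of $u_i$.

The segments $\gamma$ and $\rho\gamma$ join the same two cosets, so they agree outside those cosets. Therefore $\rho q\in\gamma$. That is, $\rho q=U^{-1}Y'$ for a prefix $Y'$ of $V$ with $|Y'|-|Y|=\chi(\rho)$.

It follows that $g'$ is conjugate to $Y'^{-1}X$, and
$$g'D=(X^{-1}U)^{-1}(Y'^{-1}V).$$
For the Levenshtein family, $Y'$ differs from $Y$ by finitely many letters. For the other two metrics, $Y'=Y$. In both cases, $(Y',X)$ and $(X^{-1}U,Y'^{-1}V)$ are pairs of positive words at finite distance. By induction, both recursive calls accept. ∎

Thus $\mathrm{Test}(U^{-1}V)$ decides closeness.

### 6.3 Closeness w.r.t. Conjugacy Distance

By Lemma 2.1 and genericity, $U,V$ are $k$-close exactly when $Uz=zV$ is an identity for some $z\in F$ with $|z|\le k$. This is decidable by Theorem 3.5.

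For closeness, we must decide whether any such $z$ exists. If $U=1$ identically, test whether $V=1$. Otherwise find a standard $x$ with $U(x)\ne1$. The solutions of $U(x)z=zV(x)$ are either absent or form a computable set $\{r^nz_0:n\in\mathbb Z\}$.

Treat $n$ as a variable, and test the identity $Ur^nz_0=r^nz_0V$. If it holds, we are done. Otherwise find a nonzero Magnus coefficient of the quotient of its two sides. This coefficient is a polynomial in $n$, and it leaves finitely many computable candidates. Test each of them.

*Proof of Theorem 3.6.* Apply the procedures of this section to each of the finitely many pairs from Proposition 3.4. If some pair is not close, the distance is infinite. Otherwise test $k=0,1,2,\dots$ until all pairs are $k$-close. ∎

## 7 Discussion and Conclusion

The edit distance of polyregular functions is computable for all six metrics of [1]. This answers the questions raised there for two-way and polyregular transducers, and includes the equivalence problem.

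The proof also explains why two functions are close. On each of finitely many patterns, a single identity between loop terms accounts for all the edits. In the one-way case, conjugacy of loops is the decisive condition. Here its role is taken by matchings of lines, which allow the two programs to enumerate the same output in unrelated ways.

We obtain no complexity bound, because several steps are searches whose termination is proved without an explicit estimate. The proof also relies on loops having bounded nesting depth. It does not cover copyful streaming transducers of exponential growth, or infinite words.

## References

1. C. Aiswarya, A. Manuel, S. Sunny. Edit distance of finite state transducers. ICALP 2024. arXiv:2404.16518.
2. C. Aiswarya, A. Manuel, S. Sunny. Deciding conjugacy of a rational relation. arXiv:2307.06777.
3. M. Bojańczyk. Polyregular functions. arXiv:1810.08760.
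4. M. Bojańczyk, G. Fabiański, R. Stefański. Polyregular equivalence is undecidable in higher-order types. arXiv:2604.11935.
5. M. Bojańczyk, S. Kiefer, N. Lhote. String-to-string interpretations with polynomial-size output. ICALP 2019.
6. M. Bojańczyk, K. Lewandowski, K. Michno. The equational theory of rational string-to-string functions. arXiv:2611.34324.
7. M. Brandenbursky, Ś. R. Gal, J. Kędra, M. Marcinkowski. Cancelation norm and the geometry of biinvariant word metrics. arXiv:1310.2921.
8. T. Colcombet, G. Douéneau-Tabot, A. Lopez. Z-polyregular functions. arXiv:2207.07450.
9. L. Dartois, P.-C. Héam, I. Jecker, S. Vescovo. Hamming distance between finite transducers. arXiv:2604.25398.
10. V. Diekert, A. Myasnikov. Group extensions over infinite words. arXiv:1011.2024.
11. Z. Dvir, R. Oliveira, A. Shpilka. Testing equivalence of polynomials under shifts. ICALP 2014.
12. E. Filiot, I. Jecker, K. Madnani, S. Sunny. Approximate problems for finite transducers. arXiv:2504.17299.
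13. E. M. Gurari. The equivalence problem for deterministic two-way sequential transducers is decidable. *SIAM J. Comput.* 11, 1982.
14. G. M. Landau, U. Vishkin. Fast string matching with k differences. *J. Comput. Syst. Sci.* 37, 1988.
15. R. Lowrance, R. A. Wagner. An extension of the string-to-string correction problem. *J. ACM* 22, 1975.
16. R. C. Lyndon. Groups with parametric exponents. *Trans. Amer. Math. Soc.* 96, 1960.
17. R. C. Lyndon, P. E. Schupp. *Combinatorial Group Theory*. Springer, 1977.
18. P. Mathew, S. Sunny. Edit distance of finite-valued transducers. ICALP 2026. arXiv:2605.06269.
19. Yu. I. Merzlyakov. Positive formulae on free groups. *Algebra i Logika* 5, 1966.
20. A. Myasnikov, V. Remeslennikov, D. Serbin. Regular free length functions on Lyndon's free Z[t]-group. *Contemp. Math.* 378, 2005.
21. I. Simon. Factorization forests of finite height. *Theoret. Comput. Sci.* 72, 1990.
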